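\documentclass[reqno,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\numberwithin{equation}{section}

\def\Q{{\bf Q}} \def\Z{{\bf Z}} \def\C{{\bf C}} \def\F{{\bf F}}
\def\R{{\mathrm R}}
\def\epsilon{\varepsilon}
\newcommand{\so}{{\mathcal O}}
\newcommand{\sm}{{\mathcal M}}
\newcommand{\sn}{{\mathcal N}}
\newcommand{\sj}{{\mathcal J}}
\newcommand{\sa}{{\mathcal A}}
\newcommand{\se}{{\mathcal E}}
\newcommand{\sff}{{\mathcal F}}
\newcommand{\gm}{{\mathfrak m}}
\newcommand{\gM}{{\mathfrak M}}
\newcommand{\gt}{{\mathfrak t}}
\newcommand{\eet}{\operatorname{\acute{e}t}}
\newcommand{\proeet}{\operatorname{pro\acute{e}t}}
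\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\res}{res}
\newcommand{\wh}{\widehat}

\begin{document}
\title[The Drinfeld tower in degree two]
{The $p$-adic \'etale cohomology of the Drinfeld tower in degree two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the geometric \'etale cohomology, with $\Q_p$-coefficients, of the coverings of Drinfeld's half-plane vanishes in degree $2$. This holds for every finite extension of $\Q_p$ and over every complete algebraically closed field, and it answers a question of Colmez and Nizio{\l}. More precisely, the group with $\Z_p$-coefficients is killed by a power of $p$. Over $\C_p$ this integral group is nonzero at every positive level.

The proof combines a finiteness theorem for line bundles with compact support, obtained on the Lubin--Tate tower by means of Cartier theory, with integration along a unipotent subgroup of $\SL_2$.
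\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, let $\breve F$ be the completion of its maximal unramified extension, and let $C$ be a complete algebraically closed extension of $\breve F$, for example $\C_p$.

\subsection{Motivation}
We begin by describing the problem.

\subsubsection{Stein curves: \'etale and pro-\'etale cohomology}
Let $Y$ be a smooth Stein curve over $C$, written as an increasing union of affinoids $V_r$. It has two $p$-adic cohomologies, which differ by the moment at which $p$ is inverted:
\begin{align*}
\R\Gamma_{\eet}(Y,\Q_p)&\simeq\big(\R\lim\nolimits_r\R\Gamma_{\eet}(V_r,\Z_p)\big)[1/p],\\
\R\Gamma_{\proeet}(Y,\Q_p)&\simeq\R\lim\nolimits_r\big(\R\Gamma_{\eet}(V_r,\Z_p)[1/p]\big).
\end{align*}
The second one is described by rational $p$-adic Hodge theory and vanishes in degree $2$ (see \cite{CDNs}). The first one is an integral invariant, and in degree $2$ it is governed by the groups
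\begin{equation}\label{intro1}
H^2_{\eet}(Y,\mu_{p^m})\simeq \Pic(Y)/p^m\simeq \R^1\lim\nolimits_rH^1_{\eet}(V_r,\mu_{p^m}).
\end{equation}
The groups $H^1_{\eet}(V_r,\mu_{p^m})$ are infinite and need not satisfy the Mittag-Leffler condition. As a result \eqref{intro1} is sensitive to the field $C$. If $Y$ is the open unit disc, then $\Pic(Y)=0$ when $C$ is spherically complete (Lazard \cite{Laz1}), whereas $H^2_{\eet}(Y,\Q_p)\neq0$ when $C=\C_p$ (Colmez--Dospinescu--Nizio{\l} \cite[Th.\,A.6]{CDN2}).

\subsubsection{The Drinfeld tower}
Let $\Omega={\bf P}^1_C\setminus{\bf P}^1(F)$ be Drinfeld's half-plane and let $\sm_n$, $n\geq0$, be the base change to $C$ of Drinfeld's tower \cite{Dr}. The space $\sm_0$ is a disjoint union of copies of $\Omega$, and $\sm_n\to\sm_0$ is finite \'etale and $\GL_2(F)$-equivariant.

Here the \'etale cohomology is of arithmetic interest: for $F=\Q_p$ and $C=\C_p$, the groups $H^1_{\eet}(\sm_n,\Q_p(1))$ realize a part of the $p$-adic local Langlands correspondence \cite{CDN1}, \cite{CDN5}. The starting point is the fact, proved in \cite{CDN1}, that $H^1_{\eet}$ is the space of $\GL_2(F)$-bounded vectors in $H^1_{\proeet}$. In their survey, Colmez and Nizio{\l} point out that the analogous statement in degree $2$ is not known.

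\begin{question}[{\cite[Sec.\,2.2.3]{CN}}]\label{question}
Is $H^2_{\eet}(\sm_n,\Q_p)=0$?
\end{question}

For $n=0$ the answer is yes, even integrally, because $\Pic(\Omega)=0$; see \cite{CDN3} for the integral cohomology of Drinfeld spaces of any dimension. For $n\geq1$ little is known about $\Pic(\sm_n)$. Taylor \cite{Tay} proved that $\Pic(\sm_1)$ has nonzero $p$-torsion, so one cannot argue as in level $0$.

\subsection{Main theorem}
We answer Question \ref{question} in the affirmative, and we show that its integral version has a negative answer.

\begin{theorem}[Cohomology in degree $2$]\label{main}
Let $n\geq1$.
\begin{enumerate}
\item The group $H^2_{\eet}(\sm_n,\Z_p)$ is killed by a power of $p$. In particular,
$$H^2_{\eet}(\sm_n,\Q_p)=0.$$
\item The group $\Pic(\sm_n)$ is the direct sum of a divisible group and of a group isomorphic to $H^2_{\eet}(\sm_n,\Z_p)$.
\item The group $H^2_{\eet}(\sm_n,\Z_p)$ is nonzero if $C=\C_p$. It is zero if $C$ is spherically complete.
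\end{enumerate}
\end{theorem}

\begin{remark}
(1) By claim (1), the description of \'etale cohomology by bounded pro-\'etale classes holds in degree $2$ as well.

(2) The cokernel of $H^1_{\eet}(\sm_n,\Z_p)\to H^1_{\eet}(\sm_n,\F_p)$ is $H^2_{\eet}(\sm_n,\Z_p)[p]$. Claims (1) and (3) show that it is nonzero over $\C_p$. Hence $\sm_n$ has an \'etale $\Z/p$-torsor which does not lift to a $\Z_p$-torsor over $\C_p$, but does lift over a spherical completion of $\C_p$.

(3) The power of $p$ that we obtain depends on $n$ and is not explicit. We do not treat Drinfeld towers of higher dimension.
\end{remark}

\subsection{Outline of the proof}
Let $Y$ be a connected component of $\sm_n$ and let $G=\SL_2(F)$. Every line bundle on $Y$ has the form $\so(\sum_iP_i)$, for a locally finite family of points $P_i$. We look for an integer $e\geq 1$ such that $\so(e\sum_i P_i)$ has a $p^m$-th root for all $m$. We first extract a root of each $\so(eP_i)$, and then choose these roots so that their tensor product converges.

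\subsubsection{Existence of roots}
Let $\Pic_c(Y)$ be the group of line bundles trivialized outside a compact set. We prove that
\begin{equation}\label{intro2}
\text{the image of $\Pic_c(Y)$ in $\Pic(Y)/p^m$ is finite.}
\end{equation}
A version of Nakayama's lemma reduces this to the finiteness of the coinvariants of $\Pic_c/p$ under a compact open subgroup of $\GL_2(F)$. These coinvariants are the cohomology, in top degree, of a quotient stack which is shared by the Drinfeld and the Lubin--Tate towers. On the Lubin--Tate side the problem becomes one about a single automorphism of an open annulus, and we solve it using the Cartier module of a local Jacobian. The same passage between the towers gives claim (3).

\subsubsection{Convergence}
Since $G$ has no nontrivial finite quotient, \eqref{intro2} implies that $(u-1)\xi$ has a $p^m$-th root $L$, for all $u\in G$ and $\xi\in\Pic_c(Y)$. We have no control over $L$. However, if $u$ is a translation $z\mapsto z+b$, then $u$ is close to the identity on affinoids lying far away in the direction of $\infty$. On such an affinoid, the root $u^*L\otimes L^{-1}$ of $(u-1)^2\xi$ is trivial, compatibly with the trivialization of $\xi$. This is what is needed for convergence.

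It remains to write a multiple of a point in the form $(u-1)^2\xi$, up to terms coming from $\Omega$. As $\log u=b\,d/dz$, this amounts to integrating a function twice on a finite union of annuli. The integer $e$ comes from the denominators of these integrations.

\subsubsection*{Organization of the paper}
Section \ref{sec2} collects general facts on line bundles and group actions. Section \ref{sec3} proves the finiteness theorem on the Lubin--Tate side. In Section \ref{sec4} we transfer it to the Drinfeld side and obtain \eqref{intro2}. Section \ref{sec5} contains the integration argument, and Section \ref{sec6} the proof of Theorem \ref{main}.

\subsubsection*{Notation and conventions}
Let $\varpi$ be a uniformizer of $F$ and $q$ the cardinality of its residue field; we normalize $|\varpi|=q^{-1}$. Let $D$ be the quaternion division algebra over $F$, with uniformizer $\varpi_D$. We set $K=\GL_2(\so_F)$, $K_l=1+\varpi^l{\rm M}_2(\so_F)$, $\check K=\so_D^\times$, and $\check K_n=1+\varpi_D^n\so_D$. We write $I\subset K$ for an Iwahori subgroup and $I_1$ for its pro-$p$-Sylow subgroup.

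A \emph{curve} is a smooth rigid analytic space of pure dimension $1$ over $C$ which is affinoid or Stein. We view it, according to need, as a Berkovich space or as an adic space; see \cite[Sec.\,8.3]{Hub} for the comparison of cohomologies. Cohomology is \'etale cohomology, and $\R\Gamma(-,\Z_p(1))=\R\lim_m\R\Gamma(-,\mu_{p^m})$. We fix an isomorphism $\Z_p(1)\simeq\Z_p$. Affinoid algebras carry the spectral norm. Picard groups are written additively.

\section{Line bundles on curves}\label{sec2}
This section contains the general results that will be used on both towers.

\subsection{Picard groups and cohomology}
Let $Y$ be a curve. For an analytic domain $Z\subset Y$, let $\Pic(Y,Z)$ be the group of isomorphism classes of pairs $(L,\sigma)$, where $L$ is a line bundle on $Y$ and $\sigma$ is a generator of $L|_Z$. A divisor $\mathfrak d$ disjoint from $Z$ has a class $[\mathfrak d]=(\so(\mathfrak d),1)$ in this group. Let $\Pic_c(Y)=H^1_c(|Y|,\so^\times)$ be the colimit of the $\Pic(Y,Z)$ over the complements $Z$ of compact sets.

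\begin{lemma}\label{basic}
Let $?\in\{\emptyset,c\}$ and $e\geq1$.
\begin{enumerate}
\item We have $H^i_?(Y,\sff)=0$ for $i\geq3$ and every torsion sheaf $\sff$. Moreover, $H^2_?(Y,\mu_e)\simeq\Pic_?(Y)/e$.
\item If $f:Y'\to Y$ is finite \'etale and surjective, the trace $\Pic_?(Y')/e\to\Pic_?(Y)/e$ is surjective. If $f$ is Galois with group $H$, it induces $(\Pic_?(Y')/e)_H\simeq\Pic_?(Y)/e$.
\item If $Y$ is affinoid, then $H^2(Y,\mu_e)=0$. If $Y$ is Stein and $\{V_r\}$ is an admissible increasing covering by affinoids, then $\Pic(Y)/e\simeq\R^1\lim_rH^1(V_r,\mu_e)$.
\end{enumerate}
\end{lemma}
\begin{proof}
These facts are standard. The completed residue fields of $Y$ have characteristic $0$ and cohomological dimension $\leq1$. Hence the higher direct images along $Y_{\eet}\to|Y|$ vanish in degrees $\geq2$ for $\sff$ and in degrees $\geq1$ for ${\bf G}_m$ (see \cite[Th.\,2.5.1, Prop.\,4.2.4]{Ber}). Since $|Y|$ has dimension $1$, claim (1) follows from the Leray spectral sequence and the Kummer sequence.

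In particular $H^2_?(Y,-)$ is right exact on torsion sheaves. Applying it to the trace $f_*\mu_e\to\mu_e$ gives claim (2).

A connected affinoid curve is a proper subdomain of a smooth projective curve \cite{vdP}. Its Picard group is thus a quotient of the group of $C$-points of a Jacobian, hence divisible. This and the Milnor sequence give claim (3).
\end{proof}

\subsection{Group actions}
\subsubsection{Automorphisms close to the identity}
\begin{lemma}\label{small}
Let $H$ be a profinite group acting on an affinoid curve $V$, continuously on $\so(V)$. For every $m$, an open subgroup of $H$ acts trivially on $H^1(V,\mu_{p^m})$.
\end{lemma}
\begin{proof}
Testing on a finite set of affinoid generators, we see that the operator $\Delta=g^*-1$ on $\so(V)$ has norm $\leq|p|^{m+4}$ for all $g$ in some open subgroup. Fix such a $g$. Following Poonen \cite{Poo}, we interpolate its iterates by
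$$\Psi^*:\so(V)\to\so(V)\langle t\rangle,\qquad f\mapsto\sum_{j\geq0}\binom{t/p^{m+2}}{j}\Delta^jf.$$
The series converges because the $j$-th binomial coefficient has norm $\leq|p|^{-j(m+3)}$. At $t=ip^{m+2}$, $i\geq0$, it specializes to $(g^i)^*$, so $\Psi^*$ is a ring homomorphism. It defines a morphism $\Psi:V\times{\bf B}\to V$, where ${\bf B}$ is the closed unit disc.

Let ${\bf B}'\subset{\bf B}$ be the disc $|t|\leq|p|^{m+2}$. Over a complete algebraically closed field, a $\mu_{p^m}$-torsor on ${\bf B}$ is the Kummer torsor of a unit $1+th(t)$ with $|h|<1$, and this unit is a $p^m$-th power on ${\bf B}'$. Thus, for $x\in H^1(V,\mu_{p^m})$, the class $\Psi^*x$ vanishes on the geometric fibers of $V\times{\bf B}'\to V$. By \cite[Th.\,5.3.1]{Ber} and the Leray spectral sequence, its restriction to $V\times{\bf B}'$ comes from $V$. Evaluating at $t=0$ and $t=p^{m+2}$ gives $g^*x=x$.
\end{proof}

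\subsubsection{Nakayama's lemma}
Let $H$ be a pro-$p$-group with chosen topological generators $h_1,\dots,h_b$. Put $a_0=p$ and $a_i=h_i-1$. For a subgroup $B$ of an $H$-module, set
$$\gM_HB=a_0B+\cdots+a_bB.$$
If $B$ is an $H$-module we abbreviate $B/\gM_HB$ to $B/\gM_H$. When $B/p$ is smooth, this is the module of coinvariants $(B/p)_H$.

The first part of the next lemma is proved like Nakayama's lemma for contramodules \cite{Pos}.

\begin{lemma}\label{nak}
Assume that $H$ acts on a Stein curve $Y$, and that $Y$ has an admissible increasing covering by $H$-stable affinoids $V_r$ on which the action is continuous.
\begin{enumerate}
\item A subgroup $B\subset\Pic(Y)/p^m$ such that $B\subset\gM_HB$ is zero.
\item Let $\Pi$ be a smooth $(\Z/p^m)[H]$-module with $\Pi/\gM_H$ finite. Then every equivariant homomorphism $\Pi\to\Pic(Y)/p^m$ has finite image.
\end{enumerate}
\end{lemma}
\begin{proof}
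Set $A_r=H^1(V_r,\mu_{p^m})$. By Lemma \ref{basic}, $\Pic(Y)/p^m$ is the cokernel of the endomorphism $\partial:(x_r)\mapsto(x_r-x_{r+1}|_{V_r})$ of $\prod_rA_r$. For a word $w=i_1\cdots i_j$ in $\{0,\dots,b\}$, put $a_w=a_{i_1}\cdots a_{i_j}$. By Lemma \ref{small}, $H$ acts on $A_r$ through a finite $p$-group. Hence $a_wA_r=0$ once the length of $w$ exceeds a bound depending on $r$.

Let $x_\emptyset\in\prod_rA_r$ represent an element of $B$. By induction on the length of $w$, choose representatives $x_w$ of elements of $B$, and elements $y_w\in\prod_rA_r$, with $x_w=\sum_ia_ix_{wi}+\partial y_w$. For every $j$ we get
$$x_\emptyset=\sum_{|w|=j}a_wx_w+\partial\Big(\sum_{|w|<j}a_wy_w\Big).$$
The sum $y=\sum_wa_wy_w$ is finite in each coordinate, and $x_\emptyset=\partial y$. This proves claim (1).

For claim (2), choose a finite submodule $\Pi_0$ with $\Pi=\Pi_0+\gM_H\Pi$, and $j$ with $\gM_H^j\Pi_0=0$. Then $\Pi=\Pi_0+\gM_H^j\Pi$ and $\gM_H^j\Pi=\gM_H^{j+1}\Pi$. By claim (1) the image of $\gM_H^j\Pi$ is zero.
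\end{proof}

\section{Finiteness on the Lubin--Tate side}\label{sec3}
Our aim here is Corollary \ref{LT}. It will follow from a statement about annuli.

\subsection{Automorphisms of annuli}
Let $E\subset C$ be a finite extension of $\breve F$, with residue field $k$, and let $\rho\in\gm_E$ be nonzero. Set
$$R=\so_E[[x,y]]/(xy-\rho),\qquad X=\{|\rho|<|x|<1\}\subset{\bf P}^1_C.$$
Let $g$ be an $\so_E$-automorphism of $R$ with $g(x)\in xR^\times$, and therefore $g(y)\in yR^\times$. It acts on $X$, and on the quotients $k[[x]]$ and $k[[y]]$ of $R$.

\begin{proposition}\label{annulus}
Assume that $g$ has infinite order on $k[[x]]$ and on $k[[y]]$. Then the group $\Pic_c(X)/(p,g-1)$ is finite.
\end{proposition}

The assumption will be used through the equalities
\begin{equation}\label{inv}
k((x))^{g=1}=k,\qquad k((y))^{g=1}=k.
\end{equation}
Indeed, a nonconstant invariant would give a nonzero invariant $h\in xk[[x]]$, and $g$ would be an automorphism of the finite extension $k((x))/k((h))$.

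\subsubsection{The local Jacobian}
We use a variant of the local Jacobian of Contou-Carr\`ere \cite{CC}. Let $\Lambda=\so_E/p^3$, a local Artinian ring. For a nilpotent (non-unital) $\Lambda$-algebra $\sn$, set
$$R_\sn=\sn\oplus x\sn[[x]]\oplus y\sn[[y]],\quad\text{with }xy=\rho.$$
Since $\rho$ is nilpotent in $\Lambda$, we have $R_\sn[1/x]=\sn((x))$ and $R_\sn[1/y]=\sn((y))$. Hence $g$ acts on these rings, and on the group
$$\sj(\sn)=\big[(1+\sn((x)))\times(1+\sn((y)))\big]\big/(1+R_\sn).$$
We write the group law of $\sj$ additively.

Let $\gt=\Lambda[x^{-1}]\oplus y^{-1}\Lambda[y^{-1}]$. We have $\sn((x))\oplus\sn((y))=R_\sn\oplus(\sn\otimes_\Lambda\gt)$. Filtering by the powers of $\sn$, we deduce that $v\mapsto1+v$ is a bijection $\sn\otimes_\Lambda\gt\to\sj(\sn)$. So $\sj$ is a smooth commutative formal group over $\Lambda$ in the sense of \cite{Zink}, and its tangent space $\gt$ is free of countable rank.

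Let $\sj(C)$ be the union of the groups $\sj(c\so_C/p^3)$, for $|p|^3\leq|c|<1$.

\begin{lemma}\label{jac}
There is a $g$-equivariant homomorphism $\sj(C)\to\Pic_c(X)/p$ with finite cokernel.
\end{lemma}
\begin{proof}
A line bundle on $X$ trivialized near the two ends extends to ${\bf P}^1$, so it is trivial on $X$. Hence $\Pic_c(X)$ is the group of pairs $(f_1,f_2)$ of germs of units at the ends $|x|\to1$ and $|y|\to1$, modulo $\so(X)^\times$.

Let $\se_x$ be the ring of germs at the first end whose Laurent coefficients in $x$ lie in $\so_C$. Equivalently, their norms on the circles $|x|=r$ have upper limit $\leq1$ as $r\to1$; in particular $\se_x$ is stable by $g$. The equivariant map $\so^+(X)[1/x]\to\se_x$ is an isomorphism modulo $p^3$, both sides becoming $(\so_C/p^3)((x))$. If $|c|<1$, the elements of $1+c\se_x$ are units of $\se_x$. The elements of $1+p^3\se_x$ are $p$-th powers near the end, because $p/(p-1)<3$. The same holds for $y$. Lifting from $\so_C/p^3$ to $\so_C$ therefore defines the required homomorphism.

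Let $(f_1,f_2)$ be a pair of units. Up to constants, which are $p$-th powers, and up to powers of $x$ and $y$, we have $f_1=1+h_1^++h_1^-$ and $f_2=1+h_2^++h_2^-$. Here $h_1^+\in x\so_C[[x]]$, $h_2^+\in y\so_C[[y]]$, and $h_1^-\in c\se_x$, $h_2^-\in c\se_y$ for some $c$ with $\max(|\rho|,|p|^3)\leq|c|<1$. After division by $(1+h_1^+)(1+h_2^+)\in\so(X)^\times$, both $f_i$ are congruent to $1$ modulo $c$. So the cokernel has order at most $p^2$.
\end{proof}

Consider the homomorphism
$$\alpha:\sj\times\sj\to\sj,\qquad(a,b)\mapsto pa+(g-1)b.$$
By Lemma \ref{jac}, Proposition \ref{annulus} will follow if we show that $\alpha$ is surjective on $\sj(C)$.

\subsubsection{The special fiber}
Let $M$ be the module of $p$-typical curves of $\sj_k$. We use the following facts from Cartier theory \cite[Ch.\,IV]{Zink}. The $W(k)$-module $M$ has operators $\mathsf F,\mathsf V$ with $\mathsf F\mathsf V=\mathsf V\mathsf F=p$ and $(\mathsf V\gamma)(t)=\gamma(t^p)$. It is $\mathsf V$-adically complete, and $M/\mathsf VM=\gt_k$. The functor of $p$-typical curves is fully faithful. It sends $\wh{\bf G}_a$ to the twisted power series ring $k[[\mathsf V]]$, with $\mathsf F=0$.

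\begin{lemma}\label{cartier}
\begin{enumerate}
\item The cokernel of $g-1$ on $\gt_k$ is finite dimensional.
\item There is an integer $\nu\geq0$ such that $\mathsf V^\nu M\subset pM+(g-1)M$.
\end{enumerate}
\end{lemma}
\begin{proof}
Over $k$ we have $\rho=0$, and there is a $g$-equivariant exact sequence
$$0\to\wh{\bf G}_m\to\sj_k\to\mathcal W_x\times\mathcal W_y\to0,\qquad \mathcal W_x(\sn)=(1+\sn((x)))/(1+\sn[[x]]).$$
The tangent space of $\mathcal W_x$ is $k((x))/k[[x]]$, whose dual is $k[[x]]dx$. By \eqref{inv}, the invariant differential forms span a space of dimension $\leq1$. This gives claim (1).

Choose curves $\gamma_1,\dots,\gamma_b\in M$ whose tangent vectors form a basis of $\gt_k/(g-1)$. By $\mathsf V$-adic approximation, they generate $\overline M=M/(pM+(g-1)M)$ over $k[[\mathsf V]]$. This ring is a noncommutative discrete valuation ring. If claim (2) fails, then $\overline M$ is not torsion, and there is a nonzero $k[[\mathsf V]]$-linear map $\lambda:\overline M\to k[[\mathsf V]]$. From $\mathsf V\lambda(\mathsf F\gamma)=\lambda(p\gamma)=0$ we get $\lambda\mathsf F=0$. Hence $\lambda$ comes from a nonzero $g$-invariant homomorphism $\sj_k\to\wh{\bf G}_a$. It kills $\wh{\bf G}_m$, so we may assume that it induces a nonzero $g$-invariant homomorphism $\lambda_x:\mathcal W_x\to\wh{\bf G}_a$.

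Put $h(t)=\lambda_x(1-t/x)\in tk[[t]]$. Points of $\mathcal W_x$ are represented by polynomials $1+c_1x^{-1}+\cdots+c_jx^{-j}$. The universal such polynomial factors as $\prod_i(1-t_i/x)$ over the ring $k[[t_1,\dots,t_j]]$, which contains $k[[c_1,\dots,c_j]]$. It follows that $h\neq0$. Write $g(x)=\theta(x)$ and let $\theta^{-1}$ be the compositional inverse of $\theta$. Then
$$1-\frac{t}{\theta(x)}=\Big(1-\frac{\theta^{-1}(t)}{x}\Big)\cdot\frac{\theta(x)-t}{x-\theta^{-1}(t)}\cdot\frac{x}{\theta(x)},$$
and the product of the last two factors lies in $1+tk[[x,t]]$. Invariance of $\lambda_x$ gives $h(\theta^{-1}(t))=h(t)$, which contradicts \eqref{inv}.
\end{proof}

\subsubsection{Lifting}
\begin{proof}[Proof of Proposition \ref{annulus}]
A curve in $\sj$ is a power series with coefficients in $\gt$, so curves lift from $k$ to $\Lambda$. Lift the curves $\gamma_1,\dots,\gamma_b$ chosen above, and put $\gamma(t)=\sum_i\gamma_i(t_i)$ for $t\in\sn^b$.

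Choose a submodule $\mathfrak s\subset\gt$, spanned by part of a basis, such that $g-1$ maps $\mathfrak s_k$ isomorphically onto $(g-1)\gt_k$. Consider the morphism of set-valued functors
$$(\sn\otimes_\Lambda\mathfrak s)\times\sn^b\to\sj(\sn),\qquad(v,t)\mapsto(g-1)(1+v)+\gamma(t).$$
Its tangent map $\mathfrak s\oplus\Lambda^b\to\gt$ is bijective modulo the nilpotent ideal $\gm_\Lambda$, hence bijective. By induction on the order of nilpotence of $\sn$, the morphism itself is bijective. Let $\tau:\sj(\sn)\to\sn^b$ be the second component of its inverse. Then
\begin{equation}\label{tau}
\tau(\gamma(t))=t,\qquad a\equiv\gamma(\tau(a))\mod(g-1)\sj(\sn).
\end{equation}

By Lemma \ref{cartier}, there are curves $\beta_i$ in $\sj_k\times\sj_k$ with $\alpha(\beta_i(t))=\gamma_i(t^{p^\nu})$. Lift them to $\Lambda$ and put $\beta(t)=\sum_i\beta_i(t_i)$. The morphism $\Phi=\tau\circ\alpha\circ\beta$ is given by $b$ power series over $\Lambda$, without constant term, which reduce over $k$ to $t_1^{p^\nu},\dots,t_b^{p^\nu}$. Lifting them to $\so_E$, we get an endomorphism of $\so_E[[t_1,\dots,t_b]]$ which makes this ring finite free over itself. Since $C$ is algebraically closed, the induced self-map of $(\gm_C)^b$ is surjective.

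So, given $a\in\sj(C)$, there is $t\in(\gm_C/p^3)^b$ with $\tau(a)=\tau(\alpha(\beta(t)))$. By \eqref{tau}, $a-\alpha(\beta(t))$ lies in $(g-1)\sj(C)$. Hence $a$ is in the image of $\alpha$.
\end{proof}

\subsection{Lubin--Tate curves}
Let $X_K$ be the generic fiber, over $C$, of the deformation space ${\rm Spf}\,\so_{\breve F}[[T]]$ of the formal $\so_F$-module of dimension $1$ and height $2$ over $k$. It is an open unit disc. For $U\subset K$ open, let $X_U\to X_K$ be the finite \'etale covering of level $U$. The group $\check K$ acts on these curves, and everything is defined over $\breve F$.

\begin{corollary}\label{LT}
Let $l\geq1$. Every open subgroup of $\check K$ contains an element $g$ such that $\Pic_c(X_{K_l})/(p,g-1)$ is finite.
\end{corollary}
\begin{proof}
A module over $\F_p[I_1/K_l]$ with finite coinvariants is finite, since $I_1/K_l$ is a finite $p$-group. By Lemma \ref{basic}(2), we may therefore replace $X_{K_l}$ by $X_{I_1}$.

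As is well known, $X_I$ is the generic fiber of $\so_{\breve F}[[x,y]]/(xy-\varpi)$. The covering $X_{I_1}\to X_I$ is Galois with group $(\F_q^\times)^2$. On an open annulus over $\breve F$, line bundles are trivial \cite{Laz1} and every unit is a monomial times a $(q-1)$-th power. By Kummer theory, $X_{I_1}$ becomes, over a finite extension $E$ of $\breve F$, a finite disjoint union of annuli with rings of integral functions of the form $R=\so_E[[x,y]]/(xy-\rho)$.

Choose $g$ in the given subgroup, of infinite order modulo $\so_F^\times$. Replacing it by a power, we may assume that it preserves each annulus and each end. Then $g(x)\in xR^\times$. It remains to check the assumption of Proposition \ref{annulus}.

The map from the annulus to $X_K$ is finite, so $|T|<1$ on it and $|T|\to1$ at both ends. Hence $T\in R$ has nonzero image in $xk[[x]]$, and $k[[T]]\to k[[x]]$ is an equivariant injection; similarly for $y$. Suppose that $g^j$ acts trivially on $k[[T]]$, for some $j\geq1$. Then $g^j$ lifts to an automorphism of the universal formal module over $k[[T]]$. Over $k((T))$ this formal module has height $1$, so its endomorphism ring is $\so_F$. Thus $g^j\in\so_F^\times$, a contradiction.
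\end{proof}

\section{Passage between the two towers}\label{sec4}
We now transfer Corollary \ref{LT} to the Drinfeld side.

\subsection{Coinvariants of Picard groups}
\subsubsection{The towers}
Let $\Sigma_n\subset\sm_n$ be the preimage of one copy of $\Omega\subset\sm_0$. It is a Galois covering of $\Omega$ with group $\check K/\check K_n$, and it is stable by $K$ and by $G=\SL_2(F)$. The space $\sm_n$ is a disjoint union of copies of $\Sigma_n$.

Let $o$ be the vertex of the Bruhat--Tits tree fixed by $K$. For $P\in\Sigma_n$, let $\delta(P)$ be the distance from $o$ to the image of $P$ in the tree, the edges having length $1$. For an integer $r\geq1$, the set $V_r=\{\delta\leq r\}$ is an affinoid stable by $K\times\check K$, and these affinoids form a Stein covering.

We need the theorem of Faltings and Fargues \cite{Fal}, \cite{Far}, in the form given by Scholze and Weinstein \cite[Th.\,6.5.4, Th.\,7.2.3]{SW} (see also \cite[Sec.\,4.1]{CDN1}).

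\begin{theorem}\label{towers}
There is a perfectoid space $\Sigma_\infty$ over $C$, with a continuous action of $K\times\check K$, and equivariant maps $\Sigma_\infty\to\Sigma_n$ and $\Sigma_\infty\to X_{K_l}$ which are pro-\'etale torsors under $\check K_n$ and $K_l$, respectively.
\end{theorem}

Fix $l$ such that $\varpi^l\in p^2\so_F$, and set
$$U=K_l,\qquad\check U=\check K_{2l},\qquad\Sigma=\Sigma_{2l},\qquad X=X_U.$$
The groups $U$ and $\check U$ are uniform pro-$p$-groups of the same dimension $b=4[F:\Q_p]$. By Lazard \cite{Laz2}, they are Poincar\'e groups of dimension $b$. So they have cohomological dimension $b$ and, on smooth $\F_p$-representations, $H^b$ is the functor of coinvariants.

\subsubsection{The comparison}
The argument below is the one used to compare the $\ell$-adic cohomologies of the two towers (see \cite{Far}, \cite[Prop.\,5.4]{Sch1}). We only keep its top degree.

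\begin{proposition}\label{compare}
The groups $\Pic_c(\Sigma)/p^m$ and $\Pic_c(X)/p^m$ are smooth representations of $U$ and $\check U$, respectively. For $?\in\{\emptyset,c\}$, there is an isomorphism
$$\Pic_?(\Sigma)/\gM_U\simeq\Pic_?(X)/\gM_{\check U}.$$
\end{proposition}
\begin{proof}
We work with adic spaces. The preimage of $V_r$ in $\Sigma_\infty$ is a quasi-compact open subset stable by $U\times\check U$. It is therefore the preimage of a $\check U$-stable quasi-compact open subset $V'_r\subset X$, which is affinoid by \cite{FM}. The $V'_r$ exhaust $X$, and the closure of $V'_r$ lies in $V'_{r+1}$. By Theorem \ref{towers} we have an equality of v-stacks
$$\mathcal Z_r:=[V_r/\underline U]=[V'_r/\underline{\check U}].$$

Let $\sff$ be the sheaf $\Z/p^m$ on $\mathcal Z_r$, or the extension by zero of $\Z/p^m$ from $\mathcal Z_{r-1}$. Its pullback to $V_r$ is an \'etale sheaf. Its v-cohomology on $V_r\times\underline U^i$ is the group of locally constant maps $U^i\to H^*(V_r,\sff)$ (see \cite[Sec.\,14, Lemma 15.6]{Sch2}). Hence $H^*(V_r,\sff)$ is smooth, and similarly for $V'_r$. We get two Cartan--Leray spectral sequences
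$$H^i(U,H^j(V_r,\sff))\Rightarrow H^{i+j}(\mathcal Z_r,\sff)\Leftarrow H^i(\check U,H^j(V'_r,\sff)),$$
compatible with change of $r$.

\vskip2mm
$\bullet$ \emph{The case $?=c$.} Take the extension by zero. Its support is closed in $\Sigma$, so $H^j(V_r,\sff)$ is the cohomology of $\Sigma$ with coefficients in the extension by zero from $V_{r-1}$. The colimit over $r$ is $H^j_c(\Sigma,\Z/p^m)$ (see \cite[Sec.\,5.3]{Hub}), and similarly for $X$. With Lemma \ref{basic}(1), this gives the smoothness. For $m=1$, the colimits of the two spectral sequences are concentrated in $i\leq b$, $j\leq2$. In total degree $b+2$ we obtain $H^2_c(\Sigma,\F_p)_U\simeq H^2_c(X,\F_p)_{\check U}$.

\vskip2mm
$\bullet$ \emph{The case $?=\emptyset$.} Take $\sff=\F_p$. By Lemma \ref{basic}(3), the spectral sequences are concentrated in $i\leq b$, $j\leq1$. In total degree $b+1$ we obtain an isomorphism of projective systems $H^1(V_r,\F_p)/\gM_U\simeq H^1(V'_r,\F_p)/\gM_{\check U}$. The functor $\R^1\lim_r$ is right exact, so it commutes with these quotients. We conclude by Lemma \ref{basic}(3).
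\end{proof}

\subsection{Consequences}
\subsubsection{Line bundles with compact support}
\begin{theorem}\label{roots}
For every $m$, the image of $\Pic_c(\Sigma)$ in $\Pic(\Sigma)/p^m$ is finite. For $u\in G$ and $\xi\in\Pic_c(\Sigma)$, the line bundle underlying $(u^*-1)\xi$ has a $p^m$-th root.
\end{theorem}
\begin{proof}
By Corollary \ref{LT} and smoothness, $\Pic_c(X)/\gM_{\check U}$ is finite. By Proposition \ref{compare}, so is $\Pic_c(\Sigma)/\gM_U$. The first claim follows from Lemma \ref{nak}(2), applied to $\Pi=\Pic_c(\Sigma)/p^m$. The group $G$ is generated by divisible subgroups, so it acts trivially on every finite set. This gives the second claim.
\end{proof}

\subsubsection{Dependence on $C$}
\begin{proposition}\label{nonzero}
Let $n\geq1$. The group $\Pic(\Sigma_n)/p$ is zero if $C$ is spherically complete, and nonzero if $C=\C_p$.
\end{proposition}
\begin{proof}
Consider the curves $\Sigma_n$, $\Sigma_1$, $\Sigma$, $X$, and $X_{I_1}$. We claim that $\Pic/p$ vanishes for one of them if and only if it vanishes for all. The coverings $\Sigma_n\to\Sigma_1$, $\Sigma\to\Sigma_1$, and $X\to X_{I_1}$ are Galois with group a $p$-group, and for them this follows from Lemma \ref{basic}(2). For the pair $\Sigma$, $X$ it follows from Proposition \ref{compare} and Lemma \ref{nak}(1).

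If $C$ is spherically complete, then $\Pic(X_{I_1})=0$ by \cite{Laz1}, since $X_{I_1}$ is a disjoint union of open annuli.

Let $C=\C_p$. The group $\Pic(X)/p$ surjects onto $\Pic(X_K)/p$, which is nonzero by \cite[Th.\,A.6]{CDN2}. Here is a direct argument. On the closed disc of radius $r\in p^{\Q}$, $|p|<r<1$, the map $f\mapsto f'(0)/f(0)$ induces a surjection from $H^1(-,\mu_p)=\so^\times/p$ onto
$$B_r=\{a\in\C_p:|a|<1/r\}\big/\{a\in\C_p:|a|<|p|/r\}.$$
These groups are countable, and the images of $B_{r'}\to B_r$ decrease strictly as $r'\to1$. A projective system of countable abelian groups which is not Mittag-Leffler has nonzero $\R^1\lim$ (Gray \cite{Gray}). We conclude by Lemma \ref{basic}(3).
\end{proof}

\section{Integration along a unipotent subgroup}\label{sec5}
The goal of this section is Proposition \ref{far}, which produces roots of $\so(eP)$ that are trivial on a given affinoid far from $P$.

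Let $Y$ be a connected component of $\Sigma$. It is stable by $G$, since $\pi_0(\Sigma)$ is finite. Let $\pi:Y\to\Omega$ be the projection, $d$ its degree, and $z$ the coordinate on $\Omega$. From now on $V_r$ denotes $\{\delta\leq r\}\subset Y$. We set $\partial=d/dz$. Up to sign, this is the infinitesimal action of the translations $z\mapsto z+b$; the same operator is a main tool in the work of Dospinescu and Le Bras \cite{DL}.

\subsection{Boundary annuli}
\subsubsection{Gluing}
Fix an integer $s\geq1$ such that $V_s$ is connected. By simultaneous semistable reduction (see \cite{Col}), there is a rational $\eta\in\,]0,1[$ such that
$$\sa=\{s<\delta<s+\eta\}$$
is a finite disjoint union of open annuli $\sa_i=\{r_i<|t_i|<1\}$. We orient them so that $|t_i|\to1$ as $\delta\to s$. Gluing the open discs $B_i=\{|t_i|<1\}$ to $W=V_s\cup\sa$, we obtain a connected smooth projective curve $\overline W$. Set
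$$Y^-=\{\delta\leq s+\eta/2\},\qquad Y^+=\{\delta\geq s+\eta/2\},\qquad S=Y^-\cap Y^+.$$
The affinoid $S$ consists of one circle in each $\sa_i$. These three sets are stable by $\SL_2(\so_F)$.

For $h\in\so(S)^\times$, glue $\so_{Y^-}\sigma^-$ and $\so_{Y^+}\sigma^+$ by $\sigma^+=h\sigma^-$, and equip the result with the generator $\sigma^+$. This defines an $\SL_2(\so_F)$-equivariant homomorphism
$$\epsilon:\so(S)^\times\to\Pic(Y,Y^+).$$
If $h$ extends to a unit on $Y^-$, then $\epsilon(h)=0$. If $h$ extends to a unit $w$ on $Y^+$, then $\epsilon(h)=(\so,w)$.

\begin{lemma}\label{glue}
Let $\mathfrak d$ be a divisor of degree $0$ supported in $V_s$, and let $m\geq1$. There is $h=(h_i)\in\prod_i(1+t_i\so_C[[t_i]])$ such that $[\mathfrak d]\equiv\epsilon(h|_S)$ modulo $p^m\Pic(Y,Y^+)$.
\end{lemma}
\begin{proof}
Choose a line bundle $L$ on $\overline W$ and an isomorphism $\so(\mathfrak d)\simeq L^{\otimes p^m}$. A rational section of $L$ has finitely many zeros and poles, so $L$ has a generator $\sigma_i$ on $B_i$. Write $1=h_i\sigma_i^{p^m}$. Then $h_i$ is a unit on $B_i$. After scaling $\sigma_i$ we have $h_i(0)=1$, hence $h_i\in1+t_i\so_C[[t_i]]$. Gluing $L|_{Y^-}$ to $\so_{Y^+}$ by means of the $\sigma_i$ gives a class $\xi\in\Pic(Y,Y^+)$, and $[\mathfrak d]-p^m\xi=\epsilon(h|_S)$.
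\end{proof}

\subsubsection{Primitives}
The condition $|z|>q^s$ defines an open and closed subset of $Y\setminus V_s$. Let $\phi_0$ be the function on $Y\setminus V_s$ which is equal to $1/z$ on this subset and to $0$ elsewhere.

Fix $u\in\SL_2(\so_F)$ acting on $\Omega$ by $z\mapsto z+b$, with $b\neq0$ so small that $\Delta=u^*-1$ has norm $\leq|p|^2$ on $\so(S)$.

\begin{lemma}\label{integrate}
There is a continuous linear map
$$\so(\sa)\to\so(S)\times\so(Y^-)\times C^2,\qquad\phi\mapsto(\psi,\chi,c_1,c_2),$$
such that $\phi=\Delta^2\psi+\chi+c_1\phi_0+c_2\phi_0^2$ on $S$.
\end{lemma}
\begin{proof}
For $\phi\in\so(\sa)$, let $\res(\phi)$ be the vector of the residues of $\phi\,dz$ on the $\sa_i$. On the kernel of $\res$, termwise integration in the coordinates $t_i$ is a continuous right inverse of $\partial$.

Every vector with sum zero is the vector of residues of a form on $\overline W$ with at most simple poles at the centers of the $B_i$. Since $dz$ generates $\Omega^1_W$, such a vector lies in $\res(\so(W))$. On the other hand, $\res(\phi_0)$ has nonzero sum. Indeed, on each $\sa_i$ where $\phi_0\neq0$, the function $|z|$ decreases as $|t_i|$ increases, so the residue of $dz/z$ is a negative integer.

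Hence $\res$ is surjective on $\so(W)\oplus C\phi_0$. Choosing a linear section, we can write
$$\phi=\partial\psi_1+\chi_1+c_1\phi_0,\qquad\psi_1\in\so(\sa),\quad\chi_1\in\so(W),$$
continuously and linearly in $\phi$. We apply this again to $\psi_1$. Since $\partial\phi_0=-\phi_0^2$, we get $\phi=\partial^2\psi_2+\chi+c_1\phi_0+c_2\phi_0^2$, with $\psi_2\in\so(\sa)$ and $\chi\in\so(W)$.

The operator $\log(1+\Delta)=\lim_jp^{-j}((u^*)^{p^j}-1)$ is a continuous derivation of $\so(S)$ which sends $z$ to $b$. So it is equal to $b\partial$. It is also equal to $\Delta\Theta$, where $\Theta=\sum_{j\geq0}(-\Delta)^j/(j+1)$ is bounded. We can thus take $\psi=b^{-2}\Theta^2(\psi_2|_S)$.
\end{proof}

\begin{corollary}\label{decomp}
There is an integer $N_0$ with the following property. For every $m\geq1$ and every divisor $\mathfrak d$ of degree $0$ supported in $V_s$, there are $\xi\in\Pic(Y,Y^+)$ and $c_1,c_2\in p^2\so_C$ such that
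$$p^{N_0}[\mathfrak d]\equiv(u^*-1)^2\xi+\big(\so,\exp(c_1\phi_0+c_2\phi_0^2)\big)\mod p^m\Pic(Y,Y^+).$$
\end{corollary}
\begin{proof}
Let $h$ run through $\prod_i(1+t_i\so_C[[t_i]])$. We have $|h_i-1|\leq|t_i|$. So the functions $\log h$ form a bounded subset of $\so(\sa)$, and $h^{p^j}$ tends to $1$ on $S$ uniformly in $h$. We can therefore choose $N_0$ such that, for all $h$:
\begin{itemize}
\item $|h^{p^{N_0}}-1|\leq|p|^2$ on $S$;
\item the elements $\psi,\chi,c_1,c_2$ attached to $p^{N_0}\log h$ by Lemma \ref{integrate} have norm $\leq|p|^2$.
\end{itemize}
Taking exponentials, we get
$$p^{N_0}\epsilon(h|_S)=(u^*-1)^2\epsilon(\exp\psi)+\epsilon(\exp\chi)+\epsilon\big(\exp(c_1\phi_0+c_2\phi_0^2)\big).$$
The function $\exp\chi$ is a unit on $Y^-$, and the last exponential is a unit on $Y^+$. We conclude by Lemma \ref{glue}.
\end{proof}

\subsection{Roots that are trivial far away}
Let $\gamma\in G$ be a diagonal matrix acting by $z\mapsto\varpi^{-2}z$. Set $e=p^{N_0}d$.

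\begin{lemma}\label{horo}
Let $m,r\geq1$. For all large enough $j$, and all $P\in V_1(C)$, we have
$$e[P]\in p^m\Pic(Y,\gamma^jV_r).$$
\end{lemma}
\begin{proof}
Put $Z=\gamma^jV_r$. We have $|z|\geq q^{2j-r}$ on $Z$. The element $\gamma^{-j}u\gamma^j$ is the translation by $\varpi^{2j}b$; it preserves $V_r$ and tends to $1$ as $j\to\infty$. By Lemma \ref{small}, for $j$ large:
\begin{enumerate}
\item[(a)] $Z\subset Y^+$, and $|q^{}|_\infty\cdot|1/z|\leq|p|^{m+2}$ on $Z$, where $|q|_\infty$ is the real number $q$;
\item[(b)] $u$ preserves $Z$ and acts trivially on $H^1(Z,\mu_{p^m})$.
\end{enumerate}

Let $a=z(P)$, so that $|a|\leq q$. The divisor $\mathfrak d=dP-\pi^*(a)$ has degree $0$ and is supported in $V_1\subset V_s$. Since $z$ is a unit on $Y$, the divisor of $1-a/z$ is $\pi^*(a)$. Corollary \ref{decomp} gives, modulo $p^m\Pic(Y,Z)$,
$$e[P]\equiv(u^*-1)^2\xi+\big(\so,\exp(c_1\phi_0+c_2\phi_0^2)\big)+p^{N_0}(\so,1-a/z).$$
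By (a), the two functions on the right are within $|p|^{m+2}$ of $1$ on $Z$. They are thus $p^m$-th powers there, and the last two terms lie in $p^m\Pic(Y,Z)$.

For the first term, note that $\xi$ defines a class in $\Pic_c(Y)$. By Theorem \ref{roots}, we can write $(u^*-1)\xi=(L^{\otimes p^m},\sigma)$. Recall that $H^1(Z,\mu_{p^m})$ classifies line bundles on $Z$ with a generator of their $p^m$-th power. So $(L|_Z,\sigma)$ defines a class in this group, and by (b) this class is fixed by $u$. This means that $L'=u^*L\otimes L^{-1}$ has a generator $\sigma'$ on $Z$ with $\sigma'^{\,p^m}=u^*\sigma\otimes\sigma^{-1}$. Hence $(u^*-1)^2\xi=p^m(L',\sigma')$ in $\Pic(Y,Z)$.
\end{proof}

\begin{proposition}\label{far}
Let $m\geq1$.
\begin{enumerate}
\item For every $P\in Y(C)$, the line bundle $\so(eP)$ has a $p^m$-th root.
\item For every $r\geq1$ there is $r'>r$ such that $e[P]\in p^m\Pic(Y,V_r)$ for all $P\in Y(C)$ with $\delta(P)\geq r'$.
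\end{enumerate}
\end{proposition}
\begin{proof}
Choose a vertex $v$ at even distance $2j$ from $o$, and at distance $\leq1$ from the image of $P$ in the tree. Then $2j\geq\delta(P)-1$. The vertex $v$ is in the $G$-orbit of $o$, and $\SL_2(\so_F)$ is transitive on the vertices at distance $2j$ from $o$. So there is $g\in G$ with $gv=o$ and $go=\gamma^jo$. We have $gP\in V_1$ and $gV_r=\gamma^jV_r$, and claim (2) follows from Lemma \ref{horo} by transport of structure. Claim (1) follows from the same lemma, applied to $gP$ and to any large $j$, by forgetting the trivialization.
\end{proof}

\section{Proof of the main theorem}\label{sec6}
It remains to pass from points to infinite divisors, and then to cohomology.

\subsection{Infinite divisors}
\begin{proposition}\label{bounded}
For every $n\geq1$ there is an integer $N$ such that $p^N$ kills $\Pic(\Sigma_n)/p^m$ for all $m$.
\end{proposition}
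\begin{proof}
By Lemma \ref{basic}(2) we may increase $n$. So it suffices to show, in the setting of Section \ref{sec5}, that $e$ kills $\Pic(Y)/p^m$.

Since $Y$ is connected and Stein, every line bundle on $Y$ has a nonzero section. It is therefore of the form $\so(\sum_iP_i)$, where the sum is finite or $\delta(P_i)\to\infty$. By Proposition \ref{far}(1), we may discard finitely many points. By Proposition \ref{far}(2), we may then assume that there are integers $r_i\to\infty$ with $P_i\notin V_{r_i}$ and
$$(\so(eP_i),1)\simeq(L_i^{\otimes p^m},\sigma_i^{p^m})\quad\text{in }\Pic(Y,V_{r_i}),$$
for some line bundles $L_i$ with generators $\sigma_i$ on $V_{r_i}$.

By Kiehl's theorem \cite{Kie}, $H^0(Y,L_i)$ is dense in $H^0(V_{r_i},L_i)$. Choose a global section $\sigma'_i$ with $|\sigma'_i/\sigma_i-1|\leq|p|^i$ on $V_{r_i}$ (we number the points by $i\geq1$). Its divisor $\mathfrak e_i$ is disjoint from $V_{r_i}$, so $\sum_i\mathfrak e_i$ is locally finite. The section $(\sigma'_i)^{p^m}$ of $\so(eP_i)$ is a meromorphic function $f_i$ on $Y$, with
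$${\rm div}(f_i)=p^m\mathfrak e_i-eP_i,\qquad|f_i-1|\leq|p|^i\ \text{ on }V_{r_i}.$$
Hence $\prod_if_i$ converges to a meromorphic function with divisor $p^m\sum_i\mathfrak e_i-e\sum_iP_i$. Thus $\so(\sum_i\mathfrak e_i)$ is a $p^m$-th root of $\so(e\sum_iP_i)$.
\end{proof}

\subsection{Passage to cohomology}
\begin{proof}[Proof of Theorem \ref{main}]
The Picard group and the integral cohomology groups of $\sm_n$ are products of copies of those of $\Sigma_n$. So it is enough to treat $\Sigma_n$. Put $\mathcal P=\Pic(\Sigma_n)$, and let $N$ be as in Proposition \ref{bounded}.

We have $p^N\mathcal P=p^{N+1}\mathcal P$. For a prime $\ell\neq p$, the groups $H^1(V_r,\mu_\ell)$ are finite \cite{Ber}, so $\mathcal P=\ell\mathcal P$ by Lemma \ref{basic}(3). Hence $p^N\mathcal P$ is divisible, and
$$\mathcal P\simeq p^N\mathcal P\oplus\mathcal P/p^N.$$
It follows that the projective system $\{\mathcal P[p^m]\}_m$ is the sum of a system with surjective transition maps and of a pro-zero system. The Kummer sequences
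$$0\to\so(\Sigma_n)^\times/p^m\to H^1(\Sigma_n,\mu_{p^m})\to\mathcal P[p^m]\to0$$
then give $\R^1\lim_mH^1(\Sigma_n,\mu_{p^m})=0$. Therefore
$$H^2(\Sigma_n,\Z_p(1))\simeq\lim\nolimits_m\mathcal P/p^m=\mathcal P/p^N.$$
This proves claims (1) and (2). The group $\mathcal P/p^N$ vanishes if and only if $\mathcal P/p$ does, so claim (3) follows from Proposition \ref{nonzero}.
\end{proof}

\end{document}
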